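\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\proof}{\noindent{\it Proof.\ }}
\newcommand{\qed}{\hspace*{\fill}$\square$\medskip}
\newcommand{\ep}{\epsilon}
\newcommand{\se}{\mathsf e}
\newcommand{\sx}{\mathsf x}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Soliton resolution in the supersonic region for Fermi--Pasta--Ulam chains of small energy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We consider infinite Fermi--Pasta--Ulam chains whose interaction potential is smooth and has a nonzero cubic term. No integrability is assumed. We prove that every solution of sufficiently small energy resolves into solitary waves outside the sound cone. For any $c$ larger than the speed of sound, the solution converges in the energy norm of the region $|n|\ge ct$ to a finite sum of solitary waves whose mutual distances tend to infinity. The data need not be smooth, localized, or close to a multi-soliton. As a consequence, there are no small supersonic bound states or travelling breathers. The KdV limit is used only on bounded intervals of KdV time, at a scale selected by the solution. The passage to infinite time rests on a sign: whatever follows the leading solitary wave accelerates it.
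\end{abstract}

\section{Introduction}

This paper is concerned with the large time behaviour of Fermi--Pasta--Ulam (FPU) chains with infinitely many particles. In terms of the momenta $p_n$ and the stretches $r_n=q_{n+1}-q_n$, the Hamiltonian is $\mathcal H=\sum_{n\in\mathbb Z}\frac12p_n^2+V(r_n)$, and the equations of motion for $u=(r,p)$ read
\be\label{fpu}
\dot r_n=p_{n+1}-p_n,\qquad \dot p_n=V'(r_n)-V'(r_{n-1}).
\ee
We assume that $V$ is smooth near $0$ and that
\[
V(0)=V'(0)=0,\qquad V''(0)=1,\qquad V'''(0)\ne0 .
\]
This covers the $\alpha$-model of \cite{FPU}, the $(\alpha+\beta)$-models, and, after normalization, the Toda and Lennard-Jones chains. The speed of sound is $1$. By conservation of energy, data which are small in $\ell^2$ give rise to global solutions which remain small.

Long waves of small amplitude are governed by two KdV equations, one for each direction of propagation. Zabusky and Kruskal \cite{ZK} observed that such waves break up into solitons, and they proposed this as the mechanism behind the FPU experiment. For the integrable Toda chain, Bambusi, Kappeler and Paul \cite{BKP} established the link with KdV on the level of the invariants. They showed that for a large number of particles, the actions and frequencies at the two edges of the spectrum are asymptotically those of two KdV solutions. A general chain has no such invariants, and the KdV approximation is known only on bounded or logarithmically long intervals of KdV time. It therefore does not tell whether the break-up into solitons is a transient or the actual fate of a solution. Our aim is to answer this question.

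Recall from \cite{FP1} that for $c>1$ close to $1$, the system \eqref{fpu} has a solitary wave $u_c(n-ct)$. Its amplitude is of order $c-1$ and its energy is of order $(c-1)^{3/2}$. For $c<-1$ we denote by $u_c$ the mirror image of $u_{-c}$ under the symmetry $q_n\mapsto-q_{-n}$.

\begin{theorem}\label{main}
There exists $\delta>0$ with the following property. For any solution $u$ of \eqref{fpu} with $\|u(0)\|_{\ell^2}<\delta$ there is an at most countable, possibly empty, family of speeds $c_j$, $|c_j|>1$, and of $C^1$ functions $x_j(t)$, so that:

{\rm(i)} $\dot x_j(t)\to c_j$ and $|x_i(t)-x_j(t)|\to\infty$ for $i\neq j$, as $t\to\infty$;

{\rm(ii)} $\sum_j\mathcal H(u_{c_j})\le\mathcal H(u)$;

{\rm(iii)} for every $c>1$,
\[
\lim_{t\to\infty}\Big\|u(t)-\sum_{|c_j|\ge c}u_{c_j}\big(\cdot-x_j(t)\big)\Big\|_{\ell^2(|n|\ge ct)}=0 .
\]
\end{theorem}

By (ii), the sum in (iii) is finite.

\begin{corollary}\label{rigid}
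Let $u\ne0$ be as in Theorem \ref{main}. Assume that there is a function $x(t)$ with $\liminf_{t\to\infty}|x(t)|/t>1$ so that
\[
\lim_{R\to\infty}\ \sup_{t\ge0}\sum_{|n-x(t)|>R}|u_n(t)|^2=0 .
\]
Then $u$ is a solitary wave.
\end{corollary}

\begin{remark}
Smallness of the energy does not make the dynamics a perturbation of the linear one. The data $\ep^2U(\ep n)$ have energy of order $\ep^3\|U\|_{L^2}^2$, so Theorem \ref{main} covers KdV profiles of any size. The number of solitary waves is not bounded in terms of the energy, and they may live on widely different scales and collide at arbitrarily late times.

We prove nothing about the region $|n|\le(1+o(1))t$. For some potentials satisfying our assumptions it contains small standing breathers \cite{Ja}. We also do not decide whether infinitely many speeds, or repeated speeds, actually occur.
\end{remark}

{\em Outline of the proof of Theorem \ref{main}:}
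We extract the right moving waves one at a time. The main difficulty is that the energy, measured in the KdV units of a given solitary wave, may be arbitrarily large. The proof has four ingredients.

First, the nonlinearity has a sign. This yields a universal estimate: behind a front of bounded speed, the energy in KdV units grows at most polynomially with the distance, whatever the total energy is (Section \ref{sec:front}).

Second, by descending induction over dyadic scales we find the largest scale at which a large energy flux occurs near the front at arbitrarily late times (Section \ref{sec:scale}). At this scale there is a KdV limit whose Schr\"odinger operator has negative spectrum (Section \ref{sec:limits}).

Third, although this limit may be unbounded at $-\infty$, an isolated soliton emerges at its front (Section \ref{sec:kdv}). In place of inverse scattering we use a transport inequality for squared eigenfunctions in which the potential does not appear.

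Fourth, the speed $s$ of a leading solitary wave $\phi$ obeys $\dot s\approx C\int\phi'v^2$, where $v$ is the rest of the solution. Behind the wave, $\phi'$ is positive. We show that this term controls all others, even when $v$ is large there (Section \ref{sec:local}). Hence the wave can lose its identity only by gaining speed, and this is excluded by choosing it as fast as possible (Section \ref{sec:end}).

{\em Related work:}
For the Toda chain with decaying data, the resolution in the supersonic region follows from inverse scattering \cite{KT}. For KdV it goes back to \cite{ES}. For non-integrable chains, the results of this type known to us concern data close to a given configuration of solitary waves. See Friesecke and Pego \cite{FP2} and Mizumachi \cite{Mi1} for one wave, Hoffman and Wayne \cite{HW} for two counter-propagating waves, and Mizumachi \cite{Mi2} for several waves of distinct speeds. Soliton resolution without integrability is known for certain energy-critical wave equations \cite{DKM,JL}, by rather different methods.

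The KdV approximation of FPU chains was justified in \cite{SW,BP}. It has recently been extended to low regularity \cite{KL2} and to logarithmically long times \cite{HJ}; for the Toda chain see \cite{KL1}. Higher order normal forms, and the obstruction to their integrability, are discussed in \cite{GPR}. For periodic chains we refer to the survey \cite{BCM}.

We borrow several ideas. The weighted energy estimates and their use in compactness arguments are due to Kato \cite{Ka} and to Martel and Merle \cite{MM}. The exponential weights are those of \cite{PW,FP2}, and the splitting of the remainder in Section \ref{sec:local} is taken from \cite{Mi1}. The repulsion of two KdV-type solitons was studied in \cite{Mi3}. The sign of the quadratic term was exploited for local decay in \cite{MuP}, and we combine it with the test function method of \cite{MiP}. The last step of Section \ref{sec:kdv} belongs to the theory of reflectionless potentials \cite{Ma}.

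\section{Scaled variables and solitary waves}\label{sec:setup}

Multiplying $u$ by a constant, we may assume that $V'(r)=r+\mathcal N(r)$ with $\mathcal N(r)=r^2+O(r^3)$. Set $w_{2n}=-p_n$ and $w_{2n+1}=r_n$, and take $2t$ as the new time. This does not change speeds. Let $\chi$ be the indicator function of the odd integers. Then \eqref{fpu} becomes
\[
\dot w=-\nabla g(w),\qquad g(w)=w+\chi\mathcal N(w),\qquad(\nabla h)_m=\tfrac12(h_{m+1}-h_{m-1}).
\]
The energy is $H(w)=\sum_me_m$, where $e=\frac12w^2+\chi\int_0^w\mathcal N$. The following class will turn out to be stable under the removal of a solitary wave.

\begin{definition}\label{asy}
A $C^1$ curve $w:[t_0,\infty)\to\ell^2$ of small norm is an asymptotic solution if $\dot w=-\nabla g(w)+f$ with $f=\Theta^{1/2}\hat f$, where:

{\rm(a)} $\Theta_m(t)=\sum_je^{-\kappa_j(t)|m-x_j(t)|}$ is a finite, possibly empty, sum, with $\kappa_j(t)\to\kappa_j>0$ and $\dot x_j(t)\to\kappa_j^{-1}\sinh\kappa_j$;

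{\rm(b)} $\|\hat f\|_{\ell^2}^2+\|\Theta^{1/2}w\|_{\ell^2}^2$ is integrable in $t$ and tends to zero.
\end{definition}

In particular $\sum_m|f_mw_m|$ is integrable, so that $H(w(t))$ has a limit $E(w)$.

{\em Scaled variables.} For $\ep>0$ we put
\[
x=\ep(m-t),\quad\tau=\frac{\ep^3t}6,\quad U=\frac w{\ep^2},\quad G=\frac g{\ep^2},\quad\se=\frac{2e}{\ep^4},\quad F=\frac{6f}{\ep^5}.
\]
Functions of $x$ are evaluated at the lattice points. For a lattice function $h$ we write
\[
\int h=\ep\sum_mh_m,\qquad(\partial h)_m=\frac{h_{m+1}-h_m}\ep,\qquad\nabla_\ep=\frac1\ep\nabla,
\]
as well as $\|h\|^2=\int h^2$ and $\|h\|_{H^1}^2=\|h\|^2+\|\partial h\|^2$. At fixed $m$ the equation reads
\[
\partial_\tau U=-6\ep^{-2}\nabla_\ep G+F,\qquad G=U+\ep^2\chi\nu(U),\qquad\nu(U)=\ep^{-4}\mathcal N(\ep^2U).
\]
As $w$ is small, $\nu(U)=U^2(1+O(w))$, the quantities $\se$, $U^2$, $G^2$ are comparable at each site, and $\int\se\le\ep^{-3}$.

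Let $T_\ep\zeta=6\ep^{-2}(\nabla_\ep\zeta-\zeta_x)$, which is an average of $\zeta_{xxx}$ over $[x-\ep,x+\ep]$. Summation by parts gives
\begin{align}
\frac d{d\tau}\int\zeta U&=\int(\zeta_\tau+T_\ep\zeta)U+6\int\chi(\nabla_\ep\zeta)\nu(U)+\int\zeta F,\label{id1}\\
\frac d{d\tau}\int\Psi\se&=\int\Psi_\tau\se+J_\Psi+2\int\Psi FG,\label{id2}
\end{align}
where
\be\label{flux}
J_\Psi=\int(T_\ep\Psi)G^2-3\int(\partial\Psi)(\partial G)^2+8\int\chi\Psi_xU^3\big(1+O(w)\big).
\ee
For \eqref{flux} we used $2G_mG_{m+1}=G_m^2+G_{m+1}^2-\ep^2(\partial G)_m^2$ and $G^2-\se=\frac43\ep^2\chi U^3(1+O(w))$. We will often use the Gagliardo--Nirenberg inequality on the odd sites,
\be\label{GN}
\sup\chi h^2\le C\|\chi h\|\,\|\partial h\| .
\ee
It also holds on intervals of unit length, with the additional term $C\|\chi h\|^2$.

The formal limit of \eqref{id1} is the KdV equation
\be\label{kdv}
U_\tau+U_{xxx}+6UU_x=0 ,
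\ee
whose soliton of speed $s$ is $\Phi_s(x)=\frac s2\sech^2(\frac12\sqrt s\,x)$.

{\em Solitary waves.} In scaled variables, the wave of speed $c=1+\ep^2s/6$ equals $R_s(x-s\tau)$ on the odd sites and $P_s(x-s\tau)$ on the even sites. Define $\kappa=\kappa(s)>0$ by $c=\sinh(\ep\kappa)/(\ep\kappa)$, so that $\kappa\to\sqrt s$ as $\ep\to0$. The following facts are essentially those of \cite{FP1}. We prove them in Appendix \ref{app:waves}.

\begin{lemma}\label{waves}
Uniformly for $s$ in a compact subset of $(0,\infty)$ and for small $\ep$:

{\rm(i)} $R_s$ and $P_s$ are $C^1$ in $s$. These functions, their first two $x$-derivatives and their $s$-derivative converge to those of $\Phi_s$ as $\ep\to0$, in the supremum norm with weight $e^{0.9\sqrt s|x|}$.

{\rm(ii)} $0\le R_s,P_s\le Ce^{-\kappa|x|}$, and $R_s'(x)\ge C^{-1}e^{-\kappa|x|}$ for $x\le-1$.
\end{lemma}

We also need the linear stability of the KdV soliton.

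\begin{theorem}[Pego--Weinstein \cite{PW}]\label{PW}
Let $0<a<\sqrt{s/3}$. The operator $\mathcal L=\partial_x(-\partial_x^2+s-6\Phi_s)$ generates a semigroup on $L^2(e^{2ax}dx)$, and $\mathcal L\Phi_s'=0$. There are $C,b>0$ so that, if $\int\Phi_sv\,dx=0$, then for some constant $\beta$
\[
\|e^{ax}(e^{\tau\mathcal L}v-\beta\Phi_s')\|_{L^2}\le Ce^{-b\tau}\|e^{ax}v\|_{L^2}\qquad\forall\,\tau\ge0 .
\]
\end{theorem}

In the sequel, constants $C$ depend only on $V$ unless otherwise indicated. A statement holds at {\em late} times if it holds for $\tau\ge T$, where $T$ may depend on $w$, on $\ep$, and on the parameter $\theta$ of Section \ref{sec:scale}.

\section{Estimates of the energy behind a front}\label{sec:front}

Let $\zeta_0$ be the positive multiple of $(1-x^2)_+$ for which $\rho=\zeta_0^6$ has integral one. Let $\Psi_0(x)=\int_{-\infty}^x\rho\,dx'$. The energy ahead of $y$, the flux through $y$ and the energy near $y$ are
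\[
M(y,\tau)=\int\Psi_0(x-y)\se,\qquad J(y,\tau)=J_{\Psi_0(\cdot-y)},\qquad\mu(y,\tau)=\int_{|x-y|\le2}\se .
\]
We denote by $\mu_o$ the contribution of the odd sites to $\mu$. By \eqref{id2},
\[
\partial_\tau M\le J+\mathsf f,\qquad\mathsf f=2\int|FG|\in L^1(d\tau).
\]
Throughout this section, $w$ is an asymptotic solution and $\ep$ is small.

\begin{lemma}\label{lemflux}
$\displaystyle J+\int\rho(x-y)(\partial G)^2\le C\mu_o\big(1+\min(\mu,M)^{2/3}\big)+C\ep^4\mu$.
\end{lemma}

\proof Let $y=0$. Since $\zeta_0$ is Lipschitz, for any $\delta>0$ we have
\[
3\partial\Psi_0\ge2\rho-C\ep^6,\qquad|T_\ep\Psi_0|\le C,\qquad\ep^2|T_\ep\Psi_0|\le\delta\rho+C_\delta\ep^6 .
\]
Multiplied by $(\partial G)^2$, the terms of order $\ep^6$ contribute $O(\ep^4\mu)$. On even sites we use
\be\label{even}
G_m^2\le2G_{m+1}^2+2\ep^2(\partial G)_m^2 .
\ee
Hence the first two terms in \eqref{flux} add up to at most $-\frac32\int\rho(\partial G)^2+C\mu_o+C\ep^4\mu$.

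For the third term let $h=\zeta_0^3G$. Apply the Leibniz rule with the undifferentiated factor $G$ placed at the odd end of each bond. This gives
\[
\|\partial h\|^2\le C\int\rho(\partial G)^2+C\mu_o+C\ep^4\mu .
\]
By \eqref{GN} and Young's inequality,
\[
\int\chi\rho|G|^3\le C\mu_o^{1/2}\|\chi h\|\sup|\chi h|\le\delta\|\partial h\|^2+C_\delta\,\mu_o^{2/3}\|\chi h\|^2 .
\]
Finally $\|\chi h\|^2\le C\mu_o$. As $\rho\le C\Psi_0^{2/3}$, H\"older's inequality also gives $\|\chi h\|^2\le C\mu_o^{1/3}M^{2/3}$. \qed

The constant in the next estimate does not involve the total scaled energy. We set $A=36$.

\begin{proposition}\label{KO}
Let $B\ge1$ and let $\tau_0$ be late. If $M(y_0,\tau)\le B$ for $|\tau-\tau_0|\le1$, then
\[
M(y_0-\ell,\tau)\le CB^3\ell^A\qquad\forall\,\ell\ge1,\ \ |\tau-\tau_0|\le\tfrac12 .
\]
\end{proposition}

\proof Let $(y_0,\tau_0)=(0,0)$. For $\ell\ge1/\ep$ the claim follows from $\int\se\le\ep^{-3}$, so let $\ell\le1/\ep$.

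On the odd sites, $\ddot w=\nabla^2(w+\mathcal N(w))+\dot f-\nabla f$. Let $\mathcal A$ denote the mean over $[x-\ep,x+\ep]$, so that $\nabla_\ep=\mathcal A\partial_x$. Testing with a compactly supported function $\Xi(x,\tau)$ yields
\be\label{test}
\iint\chi\nu(U)\mathcal A^2\Xi_{xx}=\iint\chi U\Big(\frac{1-\mathcal A^2}{\ep^2}\Xi_{xx}-\frac13\Xi_{x\tau}+\frac{\ep^2}{36}\Xi_{\tau\tau}\Big)+\mathcal R,
\ee
where $\mathcal R$ is the contribution of $f$. Take $\Xi=\eta(\tau)^6(x+\ell)_+^8\beta(x)$. Here $\eta\ge0$ is a smooth cutoff supported in $(-1,1)$ and equal to $1$ on $[-\frac34,\frac34]$, while $\beta$ is smooth, equal to $1$ for $x\le3$ and to $0$ for $x\ge4$.

At late times $|\mathcal R|\le\ell^9$. The region $x\ge2$ contributes $O(B\ell^8)$ to both sides of \eqref{test}. For $x\le2$, convexity gives $\mathcal A^2\Xi_{xx}\ge\Xi_{xx}=56\eta^6(x+\ell)_+^6$. There the bracket in \eqref{test} is at most $C\ell^5\Xi_{xx}^{1/2}+C\ep^4$ in modulus, and it vanishes for $x\le-\ell-1$. Since $\nu(U)\ge\frac12U^2$, the Cauchy--Schwarz inequality gives $\iint_{x\le2}\chi\Xi_{xx}U^2\le CB\ell^{11}$. Replacing $\ell$ by $\ell+3$, we obtain
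\be\label{oddbound}
\int_{-3/4}^{3/4}\int_{x\ge-\ell-2}\chi\se\;d\tau\le CB\ell^{11}.
\ee

Now let $y(\tau)$ move linearly from $0$ to $-\ell$ during $[-\frac34,-\frac12]$, and stay at $-\ell$ afterwards. By \eqref{even},
\[
\int\rho(x-y)\se\le C\mu_o+C\ep^2\int\rho(x-y)(\partial G)^2 .
\]
As $\ell\ep^2\le\ep$, Lemma \ref{lemflux} shows that $M=M(y(\tau),\tau)$ satisfies
\[
\dot M\le C\ell\mu_o(1+M^{2/3})+C+\mathsf f .
\]
By \eqref{oddbound}, $(1+M)^{1/3}\le CB\ell^{12}$ up to time $\frac12$. \qed

\section{The critical scale}\label{sec:scale}

Let $\Lambda$ be the absolute constant of Lemma \ref{miura}. By Lemma \ref{lemflux}, $J\le\Lambda$ implies $J\le C\mu$. Introduce
\[
W(y,\tau)=\frac12\int_{\mathbb R}e^{-|y-y'|}M(y',\tau)\,dy' .
\]
Then $W_y\le0$ and $\int e^{-|y-y'|}\mu(y')dy'\le C|W_y|$. Hence there is $K\ge1$, depending only on $V$, so that
\be\label{defK}
\frac12\int_{\{J\le\Lambda\}}e^{-|y-y'|}J(y',\tau)\,dy'\le\frac K2|W_y(y,\tau)| .
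\ee
We fix a small number $\theta>0$, to be chosen in terms of $V$, and set $D=2\log(1/\theta)$. A {\em scale} is a number $\ep=2^i$, $i\in\mathbb Z$. At a given scale, $(y,\tau)$ is a {\em front point of level $B$} if $M(y,\tau')\le B$ for $\tau-1\le\tau'\le\tau$.

\begin{definition}
A scale is calm if every late front point $(y_0,\tau_0)$ of level $\theta$ satisfies
\[
M\big(y_0+D+1+K(\tau-\tau_0),\tau\big)\le2\theta\qquad\forall\,\tau\ge\tau_0 .
\]
A scale with $\ep^3\le2E(w)/\theta$ is active if there are front points $(y,\tau)$ of level $2\theta$, with $\tau$ arbitrarily large, so that $J(y',\tau)>\Lambda$ for some $y'\ge y-2D$.
\end{definition}

If $\ep^3>2E(w)/\theta$, then $\int\se\le\theta$ at late times and the scale is calm. We take $E(w)$ so small that all other scales are small enough for Section \ref{sec:front} to apply.

\begin{lemma}\label{cone}
Let $j\ge1$ and let $2^j\ep$ be calm. Let $(y_0,\tau_0)$ be a late front point of level $8^j\theta$ at the scale $\ep$, and put $Y(\tau)=y_0+4^jK(\tau-\tau_0)$. Then
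\begin{align*}
M(Y(\tau)+D+5,\tau)&\le2\cdot8^j\theta&&\forall\,\tau\ge\tau_0,\\
M(Y(\tau)-\ell,\tau)&\le C_j(D+\ell)^A&&\forall\,\tau\ge\tau_0-\tfrac12,\ \ell\ge0 .
\end{align*}
\end{lemma}

\proof Passing from $\ep$ to $2^j\ep$ multiplies $x$ by $2^j$, $\tau$ by $8^j$ and the energy by $8^{-j}$. Thus $(2^j(y_0+2),8^j\tau_0)$ is a front point of level $\theta$ at the scale $2^j\ep$, which gives the first bound. The second one follows from the first and Proposition \ref{KO}. \qed

\begin{proposition}\label{descend}
If $2\ep$ is calm and $\ep$ is not active, then $\ep$ is calm.
\end{proposition}

\proof Translate a late front point of level $\theta$ to $(0,0)$. We may assume $\int_0^\infty\mathsf f\,d\tau\le\theta/4$. With $Y(\tau)=D+K\tau$, we claim that
\be\label{barrier}
W(y,\tau)<\theta+\frac\theta4e^{-(y-Y(\tau))/2}+\int_0^\tau\mathsf f\,d\tau'\qquad\forall\,y\ge Y(\tau),\ \tau\ge0 .
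\ee
This implies $W(Y,\tau)\le\frac32\theta$. As $M$ is monotone in $y$, it follows that $M(Y+1,\tau)\le2\theta$, which is the assertion.

By Lemma \ref{cone}, $W(y,0)\le\theta+CD^Ae^{-y}$. Since $e^{-D}=\theta^2$, \eqref{barrier} holds at $\tau=0$. Moreover $W\to0$ as $y\to\infty$, locally uniformly in $\tau$. So if \eqref{barrier} fails, there is a first time $\tau$ and a point $y\ge Y(\tau)$ at which equality holds. Comparing derivatives in $y$, and along the line of slope $K$, we find at this point
\be\label{touch}
|W_y|\ge\frac\theta8e^{-(y-Y)/2},\qquad W_\tau+KW_y\ge\mathsf f .
\ee

Now $(Y+1,\tau)$ is a front point of level $2\theta$. As $\ep$ is not active, $J(y',\tau)\le\Lambda$ for $y'\ge Y-D$. For $y'=Y-\ell$ with $\ell\ge D$, Lemmas \ref{lemflux} and \ref{cone} give $J\le C\ell^{2A}$. By \eqref{defK},
\[
W_\tau+KW_y\le-\frac K2|W_y|+CD^{2A}\theta^2e^{-(y-Y)}+\mathsf f .
\]
For small $\theta$ this contradicts \eqref{touch}. \qed

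By descending induction, either all scales are calm, or there is a largest active scale and all larger scales are calm. In the second case we call the largest active scale {\em critical}. Let $\phi_c(\cdot-x)$ denote the solitary wave in the variables $w$, centered at $x$. Theorem \ref{main} will follow by iterating the next result.

\begin{theorem}\label{extract}
There are $\theta,E_0>0$ with the following property. Let $w$ be an asymptotic solution with $E(w)<E_0$ and with a critical scale $\ep$. Then there are $C^1$ functions $c(t)$, $x(t)$ with a common limit
\[
c_\infty=\lim c(t)=\lim\dot x(t)\ge1+\ep^2/2,
\]
so that $w-\phi_{c(t)}(\cdot-x(t))$ is an asymptotic solution. Its weight is $\Theta+e^{-\kappa_*(t)|m-x(t)|}$, where $c(t)=\kappa_*^{-1}\sinh\kappa_*$.
\end{theorem}

We argue by contradiction. Until Section \ref{sec:end}, $w^k$ is a sequence of counterexamples with $E(w^k)\to0$ and with critical scales $\ep_k$. Then $\ep_k\to0$. We always work at the scale $\ep_k$, and at times $\tau\ge T_k$. Here $T_k$ is so large that Lemma \ref{cone} applies for all $j\ge1$, and that $\|F\|^2+\mathsf f$ is at most $1/k$, both pointwise and after integration over $[T_k-1,\infty)$. One more condition on $T_k$ is imposed in Step 2 of the proof of Proposition \ref{local}.

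\section{Limits at the critical scale}\label{sec:limits}

Along a subsequence, consider front points of bounded level at times $\ge T_k$, and translate them to $(0,0)$. Assume that the energy escaping to the right satisfies
\be\label{escaping}
m_\infty:=\lim_{y\to\infty}\limsup_{k\to\infty}M^k(y,0)<3\theta .
\ee
We identify $U^k$ with its piecewise constant interpolation.

\begin{lemma}\label{compact}
Along a further subsequence, $U^k(\tau)\to U(\tau)$ in $L^2_{loc}(\mathbb R)$, weakly for every $\tau>-\frac12$ and strongly for almost every such $\tau$. The limit solves \eqref{kdv}, it is continuous in $\tau$ with values in $L^2_{loc}$, and $U_x\in L^2_{loc}(dx\,d\tau)$. For compactly supported $\Psi$,
\be\label{kato}
\frac d{d\tau}\int\Psi U^2=\int(\Psi_\tau+\Psi_{xxx})U^2-3\Psi_xU_x^2+4\Psi_xU^3 .
\ee
Furthermore:

{\rm(a)} If $U^k(\tau)$ converges strongly and $\tau\ge0$, then $\limsup_kM^k(y,\tau)\le m_\infty+\int_{y-1}^\infty U(\tau)^2dx$.

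{\rm(b)} If $\tau\ge2$ and $\int_y^\infty U(\tau')^2dx\le B$ for $\tau-2\le\tau'\le\tau$, then $(y+1,\tau)$ is a front point of level $B+3\theta$ for large $k$. If moreover $B\le1$, then $\int_{y-\ell}^\infty U(\tau)^2dx\le C_\theta(1+\ell)^A$ for all $\ell\ge0$.

{\rm(c)} For some $y_*$, one has $\int_{y_*+4K\tau}^\infty U(\tau)^2dx\le16\theta$ for all $\tau\ge0$.
\end{lemma}

\proof By Lemma \ref{cone}, $M^k$ is locally bounded, uniformly in $k$. Integrating Lemma \ref{lemflux} in time, we bound $\partial G^k$ in $L^2_{loc}(dx\,d\tau)$. By \eqref{id1}, the functions $\int\zeta U^k$ are equicontinuous in $\tau$. Also $|G^k-U^k|\le C|w^k||U^k|$, and $w^k$ is uniformly small. The convergence now follows from the Aubin--Lions argument. It implies $2\chi\nu(U^k)\rightharpoonup U^2$, so that \eqref{id1} gives \eqref{kdv}. As $U^2$ and $U_x$ belong to $L^2_{loc}$, mollification in $x$ proves \eqref{kato} in integrated form, between any two times. Together with weak continuity, this gives strong continuity.

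On a bounded time interval $[0,T]$ and for large $y$ we have $J\le C\mu$, with a constant independent of $k$ and $y$. Averaging the inequality $\partial_\tau M\le C\mu+\mathsf f$ over $y\in[Y,2Y]$, we get $M^k(2Y,\tau)\le M^k(Y,0)+CT/Y+1/k$. Hence
\be\label{tails}
\lim_{Y\to\infty}\limsup_k\sup_{0\le\tau\le T}M^k(Y,\tau)\le m_\infty .
\ee
This proves (a). Since $\partial_\tau M^k$ is locally bounded from above and (a) holds at almost all times, the first claim in (b) follows. The second one is then a consequence of Lemma \ref{cone}. Finally, by \eqref{tails}, $(Y,1)$ is a front point of level $3\theta$ for large $Y$ and $k$. So (c) follows from Lemma \ref{cone} with $j=1$. \qed

We call such a function $U$ an {\em admissible limit}. For a potential $U\in L^2_{loc}(\mathbb R)$ set
\[
S(U)=4\sup\Big\{\int U\varphi^2-\varphi_x^2\;dx\ :\ \varphi\in C_c^\infty(\mathbb R),\ \|\varphi\|_{L^2}=1\Big\}.
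\]
Thus $-S(U)/4$ is the bottom of the spectrum of $-\partial_x^2-U$. In particular $S(\Phi_s)=s$, the ground state being $\Phi_s^{1/2}$.

\begin{lemma}\label{nonempty}
There is an admissible limit with $S(U(0))>4$.
\end{lemma}

\proof As $\ep_k$ is active, there are front points $(y_k,\tau_k)$ of level $2\theta$, with $\tau_k\ge T_k$, and points $y_k'\ge y_k-2D$ so that $J(y_k',\tau_k)>\Lambda$. By Lemma \ref{lemflux}, $y_k'\le y_k+3$. The front points yield an admissible limit $U$ with $m_\infty\le2\theta$. After translating in $x$, we may assume $y_k'=0$.

By Lemma \ref{lemflux}, $\int\rho(\partial G^k)^2$ is bounded at time $0$. Hence $G^k(0)\to U(0)$ locally uniformly on $(-1,1)$, and $\rho^{1/2}G^k$ is bounded on the odd sites. Since $\rho^{1/2}$ and $\rho''$ vanish at $\pm1$, we can pass to the limit in \eqref{flux}. This gives, at time $0$,
\[
\int\rho\,(4U^3-3U_x^2)+\rho''U^2\;dx\ge\Lambda .
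\]
Lemma \ref{miura} now implies $S(U(0))>4$. \qed

\section{Asymptotics of the KdV limits}\label{sec:kdv}

In this section $U$ is an admissible limit. By Lemma \ref{lax}, for each $\xi\in\mathbb C$ the Lax system
\be\label{laxsys}
\psi_{xx}=(\xi^2-U)\psi,\qquad\psi_\tau=U_x\psi-(2U+4\xi^2)\psi_x
\ee
has a two-dimensional space of solutions, with $\psi$ and $\psi_x$ continuous. The second equation can be written as $\psi_\tau=-4\psi_{xxx}-6U\psi_x-3U_x\psi$. Multiplying by $\bar\psi$ and eliminating $U$ by means of the first equation, we get
\be\label{transport}
\partial_\tau|\psi|^2+\partial_x\mathcal F_0=0,\qquad\mathcal F_0=(|\psi|^2)_{xx}-6|\psi_x|^2+6\re(\xi^2)|\psi|^2 .
\ee

This identity has two consequences. First, suppose that $U$ is bounded in $L^2(y-1,y+1)$. Then all norms of $\psi$ on that interval which appear in \eqref{transport} are comparable, so $\int\rho(x-y)|\psi|^2$ changes at most by a factor $e^{C|\tau|}$. Hence a solution which decays exponentially at $+\infty$ at one time does so, together with $\psi_x$, locally uniformly in time.

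Second, let $\sx=x-y_0-6\re(\xi^2)\tau$ with $y_0\in\mathbb R$. A direct computation shows that for $\sx>0$
\be\label{hardy}
\partial_\tau\big(\sx^4|\psi|^2\big)+\partial_x\mathcal F=-24\,\sx\,|\psi+\sx\psi_x|^2\le0 ,
\ee
where $\mathcal F=\sx^4\mathcal F_0-4\sx^3(|\psi|^2)_x-12\sx^2|\psi|^2$. Note that $\mathcal F=0$ at $\sx=0$, and that $\mathcal F=-4\sx^4|\psi_x|^2\le0$ at a zero of $\psi$. Therefore \eqref{hardy} can be integrated over a half line without any knowledge of $U$ to the left of it.

Define the front of $U$ by
\[
X(\tau)=\inf\Big\{y:\int_y^\infty U(\tau)^2dx\le32\theta\Big\}.
\]
By Lemma \ref{compact}(c), $X(\tau)\le y_*+4K\tau$.

\begin{lemma}\label{escape}
If $\xi\ge1$ and $S(U(\tau_0))>4\xi^2$ for some $\tau_0\ge0$, then $\liminf_{\tau\to\infty}X(\tau)/\tau\ge4\xi^2$.
\end{lemma}

\proof Let $y\ge X(\tau)$. Since $\theta$ is small, the equation
\[
\omega(x)=-\int_x^\infty e^{-2\xi(x'-x)}(U+\omega^2)\,dx'
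\]
has a solution of norm $O(\theta^{1/2})$ in $L^2\cap L^\infty(y,\infty)$. Then $\psi_x/\psi=-\xi-\omega$ defines the decaying solution of the first equation in \eqref{laxsys}. Let $\psi$ be the solution of \eqref{laxsys} which is of this form, and positive for large $x$, at time $\tau_0$. It remains of this form at later times.

Let $Z(\tau)\in[-\infty,X(\tau)]$ be the last zero of $\psi(\tau)$. As $S(U(\tau_0))>4\xi^2$, there is no positive solution on $\mathbb R$ at time $\tau_0$, so $Z(\tau_0)$ is finite. The zeros of $\psi$ are simple. Hence $Z$ is continuous, and $\psi_1=\psi1_{x>Z}$ belongs to $H^1_{loc}(dx\,d\tau)$. For almost every $\tau$ one has $\psi(\tau)\in H^3_{loc}$, and we can integrate \eqref{hardy} over $\{x>Z,\ \sx>0\}$. We find that $\int\sx_+^4\psi_1^2dx$ is nonincreasing. Dividing by $y_0^4$ and letting $y_0\to-\infty$ yields
\be\label{L2psi}
\int\psi_1(\tau)^2dx\le\int\psi_1(\tau_0)^2dx<\infty\qquad\forall\,\tau\ge\tau_0 .
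\ee

Let $T$ be large; the constants below do not depend on it. Ahead of the front,
\[
\partial_\tau\log\psi=U_x+(2U+4\xi^2)(\xi+\omega).
\]
Average this identity against a bump of width $T$ supported in $[5KT,7KT]$. For $\tau_0\le\tau\le T$ the result is $4\xi^3+O(T^{-1/2})$. Moreover, the integral of $|\omega|$ over an interval of length $O(T)$ is $O(T^{1/2})$. Consequently
\[
\log\psi(y,T)=\xi(4\xi^2T-y)+O(T^{1/2})\qquad\text{if }y\ge X(T),\ |y|\le4\xi^2T .
\]
Comparing with \eqref{L2psi}, we get $X(T)\ge4\xi^2T-O(T^{1/2})$. \qed

\begin{proposition}\label{emerge}
Let $S(U(0))>4$. Then there is $s_0$ with $S(U(0))\le s_0\le4K$ and with the following property. Put $a=0.55\sqrt{s_0}$. For any $\delta>0$ there are $y_1$ and $\tau_1>0$ so that, for all large $k$:

{\rm(a)} $(y_1+CD,\tau_1)$ is a front point of level $64\theta$;

{\rm(b)} $U^k(\tau_1)=\Phi_{s_0}(x-y_1)+v_1+v_2$, where $v_1$ is supported in $x\ge y_1+1/\delta$, and
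\[
\int\se(v_1)\le m_\infty+\delta,\qquad\|e^{a(x-y_1)}v_2\|\le\delta .
\]
\end{proposition}

\proof Let $s_0=\limsup_{\tau\to\infty}X(\tau)/\tau\le4K$. By Lemma \ref{escape}, $S(U(\tau))\le s_0$ for all $\tau\ge0$.

{\em Step 1: a second limit.} Let $3\le s_j\uparrow s_0$, with $s_j<s_0$. The function $X(\tau)-s_j\tau$ is unbounded above, but locally bounded above. So there are times $t_j\to\infty$ with $X(t_j)\ge s_jt_j$ and
\[
X(\tau)\le X(t_j)+1-s_j(t_j-\tau)\qquad\text{for }0\le\tau\le t_j .
\]
Set $U_j(x,\tau)=U(x+X(t_j)+1,\tau+t_j)$. For $2-t_j\le\tau\le0$, Lemma \ref{compact}(b) gives
\be\label{past}
\int_{s_j\tau}^\infty U_j^2dx\le32\theta,\qquad\int_{s_j\tau-\ell}^\infty U_j^2dx\le C_\theta(1+\ell)^A .
\ee
By \eqref{kato} and the argument of Lemma \ref{compact}, a subsequence converges to a solution $\tilde U$ of \eqref{kdv} on $\tau<0$. It has the same regularity as $U$, it satisfies \eqref{past} with $s_0$ in place of $s_j$, and $S(\tilde U(\tau))\le s_0$.

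{\em Step 2: exponential decay.} Let $b^2<s'$, and let $\varphi=\sech b(x-Y(\tau))$ with $\dot Y=s'$. Put $\Psi=\int_{-\infty}^x\varphi^2dx'$. By \eqref{past}, this weight is allowed in \eqref{kato}, which becomes
\[
\frac d{d\tau}\int\Psi U_j^2=-(s'-b^2)\int\varphi^2U_j^2-3\int(\varphi U_j)_x^2+4\int\varphi^2U_j^3 .
\]
On an interval $I$ of unit length, with $\mu_I=\int_IU_j^2$, the Gagliardo--Nirenberg inequality bounds the cubic term by
\[
\int_I(\varphi U_j)_x^2+C(\mu_I^{1/2}+\mu_I^{2/3})\int_I\varphi^2U_j^2 .
\]
Fix $\sigma\le0$ and $L\ge0$. Take $b=1$, $s'=2$ and $Y(\sigma)=s_j\sigma+L$. Ahead of the line $x=s_j\tau$ the cubic term is absorbed, as $\theta$ is small. Behind this line it contributes at most $C_\theta e^{-2(L+\sigma-\tau)}$, by \eqref{past}. The value of $\int\Psi U_j^2$ at $\tau=2-t_j$ tends to zero as $j\to\infty$, because $X(t_j)\ge3t_j$. Integrating in time gives
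\be\label{tight}
\limsup_{j\to\infty}\int_{s_j\sigma+L}^\infty U_j(\sigma)^2dx\le C_\theta e^{-2L}.
\ee
Thus $\int_{s_0\tau+L}^\infty\tilde U^2$ is as small as we wish for large $L$, uniformly in $\tau$. We can therefore repeat the argument for $\tilde U$, with any $b^2<s'<s_0$ and integrating from $\tau=-\infty$. The result is
\be\label{decay}
\int_{s_0\tau+L}^\infty\tilde U(\tau)^2dx\le C_{\theta,b}\,e^{-2bL}\qquad\forall\,b<\sqrt{s_0},\ L\ge0,\ \tau<0 .
\ee

{\em Step 3: $\tilde U$ is reflectionless.} Put $\xi_0=\sqrt{s_0}/2>1$. By \eqref{decay}, the Volterra equation
\[
\mathfrak m(x,\tau,\xi)=1-\int_x^\infty\frac{1-e^{-2\xi(x'-x)}}{2\xi}\,\tilde U(x',\tau)\,\mathfrak m(x',\tau,\xi)\,dx'
\]
has a solution which is analytic in $\re\xi>-\xi_0$. For fixed $\xi$, both $\mathfrak m$ and $\mathfrak m_x$ are bounded on $x\ge s_0\tau$.

The function $\psi_\xi=e^{-\xi x+4\xi^3\tau}\mathfrak m$ solves \eqref{laxsys}. Indeed, for $\re\xi>0$ the decaying solution of \eqref{laxsys} is a time dependent multiple of $e^{-\xi x}\mathfrak m$. The factor is identified by averaging the second equation over unit intervals and letting $x\to\infty$. For the other values of $\xi$ the claim follows by analytic continuation.

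Let $\xi$ be close to $\frac12$ and consider $\psi=\psi_{-\xi}$, which grows at $+\infty$. On the strip $0\le x-s_0\tau\le2$ we have $|\psi|^2+|\psi_x|^2\le Ce^{\alpha\tau}$, where $\alpha=2\re(\xi s_0-4\xi^3)>0$. Fix $\sigma<0$, let $\tau_0<\sigma$, and choose $y_0$ so that $\sx=0$ at the point $(s_0\tau_0,\tau_0)$. Let $\beta$ be a smooth cutoff, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Integrating \eqref{hardy} against $\beta(x-s_0\tau)$ gives
\[
\int_{-\infty}^{s_0\sigma}\sx_+^4|\psi(\sigma)|^2dx\le C(1+|\tau_0|)^4\Big(e^{\alpha\tau_0}+\int_{\tau_0}^\sigma e^{\alpha\tau}d\tau\Big).
\]
Since $6\re\xi^2<s_0$, for fixed $x$ the ratio $\sx/|\tau_0|$ at time $\sigma$ has a positive limit as $\tau_0\to-\infty$, independent of $x$. By Fatou's lemma, $\psi_{-\xi}(\sigma)$ is square integrable at $-\infty$.

{\em Step 4: $\tilde U$ is a soliton.} The operator $-\partial_x^2-\tilde U(\sigma)$ is bounded below by $-\xi_0^2$. Hence it is in the limit point case at both ends (see \cite{CG}). Let $\mathfrak g(x,\xi)$ be $2\xi$ times its diagonal Green function at the energy $-\xi^2$. This function is analytic in $\{\re\xi>0\}\setminus(0,\xi_0]$. By Step 3, for nonreal $\xi$ near $\frac12$,
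\[
\mathfrak g(x,\xi)=\mathfrak m(x,\sigma,\xi)\,\mathfrak m(x,\sigma,-\xi).
\]
The right hand side is even and analytic in $|\re\xi|<\xi_0$. Hence $\mathfrak g$ extends to an even analytic function on $\mathbb C\setminus\{\pm\xi_0\}$.

The Green function is a Herglotz function of the energy. So $\mathfrak g$ has at most simple poles at $\pm\xi_0$, and it grows at most polynomially in $|\re\xi|\ge\frac12$. In $|\re\xi|\le\frac12$ it tends to $1$ as $\xi\to\infty$. By Liouville's theorem,
\[
\mathfrak g=1+\frac{d(x)}{\xi^2-\xi_0^2},\qquad d(x)\to0\ \text{ as }x\to\infty .
\]
Being a product of two solutions, $\mathfrak g$ satisfies $\mathfrak g_{xxx}+4(\tilde U-\xi^2)\mathfrak g_x+2\tilde U_x\mathfrak g=0$. Comparing powers of $\xi^2$ yields $\tilde U=2d$ and $\tilde U_{xxx}+6\tilde U\tilde U_x=s_0\tilde U_x$. The only solutions on $\mathbb R$ which decay at $+\infty$ are $0$ and the translates of $\Phi_{s_0}$.

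{\em Step 5: conclusion.} We have $\int_{-1}^\infty U_j(0)^2dx=32\theta$. By \eqref{kato} and \eqref{past}, $\int_{-3}^\infty U_j(\sigma)^2dx\ge16\theta$ for all $\sigma<0$ close to $0$, uniformly in $j$. Choose such a $\sigma$ for which $U_j(\sigma)\to\tilde U(\sigma)$ strongly and, for every $j$, $U^k(t_j+\sigma)\to U(t_j+\sigma)$ strongly. By \eqref{tight}, $\int_{-3}^\infty\tilde U(\sigma)^2dx\ge16\theta$. Hence $\tilde U(\sigma)=\Phi_{s_0}(x-\tilde y)$ with $\tilde y\ge-CD$.

Set $\tau_1=t_j+\sigma$ and $y_1=X(t_j)+1+\tilde y$. Then (a) follows from \eqref{past} and Lemma \ref{compact}(b). For (b), let $v_1=U^k(\tau_1)1_{x>y_1+R}$, and choose successively $R$, $j$ and $k$ large. The bound on $v_1$ follows from Lemma \ref{compact}(a) and \eqref{tight}. For $v_2$ we use (a) and Lemma \ref{cone} far to the left, strong convergence on bounded sets, and $a<\sqrt{s_0}$ for $x>y_1+R$. \qed

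\section{Persistence of the leading solitary wave}\label{sec:local}

In this section $4\le s_0\le4K$, $a=0.55\sqrt{s_0}$ and $\Phi=\Phi_{s_0}$. What matters about $a$ is that
\[
\tfrac12\sqrt{s_0}<a<\sqrt{s_0/3}.
\]
Given a path $y(\tau)$, we write $x$ for $x-y(\tau)$. We fix an odd function $\zeta_1\in C_c^\infty(-1,1)$, not identically zero, with $\zeta_1\le0$ for $x>0$. Then $\int\zeta_1\Phi'dx>0$.

\begin{lemma}\label{linear}
For any $C_0>0$ there are $\delta_0,C>0$ so that the following holds. Let $\ep\le\delta_0$ and $|\dot y-s_0|\le\delta_0$. On $[\tau_1,\tau_2]$, let $v$ solve
\be\label{lineq}
\partial_\tau v=-6\ep^{-2}\nabla_\ep v-12\nabla_\ep(\chi\Phi v)+\gamma(\tau)\Phi'+\nabla_\ep h_1+h_2 ,
\ee
with $z=e^{ax}v\in\ell^2$. Assume that $|\gamma|\le C_0\|z\|+\mathsf b$ and that
\[
\|e^{ax}h_1\|+\|e^{ax}h_2\|+\Big|\int\Phi v\Big|+\Big|\int\zeta_1v\Big|\le\mathsf b(\tau).
\]
Then
\[
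\sup_{[\tau_1,\tau_2]}\|z\|^2+\int_{\tau_1}^{\tau_2}\|z\|_{H^1}^2d\tau\le C\|z(\tau_1)\|^2+C\int_{\tau_1}^{\tau_2}\mathsf b^2d\tau .
\]
\end{lemma}

\proof The first term in \eqref{lineq} and the motion of the weight contribute to $\frac12\frac d{d\tau}\|z\|^2$ the amount
\[
-a\big(\dot y-a^2+O(\ep^2)\big)\|z\|^2-3\ep^{-1}\sinh(a\ep)\|\partial z\|^2 .
\]
Summing by parts in the other terms, we get for some $\beta>0$
\be\label{basic}
\frac d{d\tau}\|z\|^2+\beta\|z\|_{H^1}^2\le C\int e^{-|x|}z^2+C\mathsf b^2 .
\ee
It therefore suffices to find $T$, $\delta_0$ and $C$ so that, on any interval of length $T$, which we take to be $[0,T]$,
\[
\|z(T)\|^2\le\tfrac12\|z(0)\|^2+C\int_0^T\mathsf b^2d\tau .
\]
If this fails for a given $T$, there is a sequence of solutions with $\ep\to0$, $\dot y-s_0\to0$, $\int\mathsf b^2\to0$, $\|z(0)\|\le1$ and $\|z(T)\|^2\ge\frac12$. We may assume that $s_0$ converges. By \eqref{basic} and the argument of Lemma \ref{compact}, a subsequence converges in $L^2_{loc}(dx\,d\tau)$. The limit $\bar v$ solves $\bar v_\tau=\mathcal L\bar v+\bar\gamma\Phi'$, with $\|e^{ax}\bar v(0)\|\le1$ and $\int\Phi\bar v=\int\zeta_1\bar v=0$.

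Thus $\bar v-e^{\tau\mathcal L}\bar v(0)$ is a multiple of $\Phi'$. Theorem \ref{PW} and the condition $\int\zeta_1\bar v=0$ give $\|e^{ax}\bar v(\tau)\|\le Ce^{-b\tau}$. By scaling, $C$ and $b$ are uniform in $s_0$. Inserting this bound in \eqref{basic}, we obtain
\[
\limsup\|z(T)\|^2\le e^{-\beta T}+C\int_0^Te^{-\beta(T-\tau)-2b\tau}d\tau .
\]
For large $T$ this is less than $\frac12$, a contradiction. \qed

We now start from the data of Proposition \ref{emerge}, with $\delta\le\theta$ so small that $m_\infty+\delta<3\theta$. We drop the index $k$. The symbol $o(1)$ denotes quantities which are as small as we wish if $\theta$ is small and then $k$ is large.

Let $\phi$ be the lattice function equal to $R_s(x)$ on the odd sites and to $P_s(x)$ on the even sites. We write $U=\phi+v$ and determine $s(\tau)$ and $y(\tau)$ by
\be\label{orth}
\int G(\phi)v=0,\qquad\int\zeta_1v=0 .
\ee
By Lemma \ref{waves} and the implicit function theorem, this is possible as long as $\|e^{-a|x|}v\|$ is small. At time $\tau_1$ it changes $s_0$, $y_1$ and $e^{ax}v_2$ by $O(\delta)$. With $\gamma=\dot y-s$,
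\be\label{veq}
\partial_\tau v=-6\ep^{-2}\nabla_\ep\big(G(\phi+v)-G(\phi)\big)+\gamma\phi'-\dot s\,\partial_s\phi+F .
\ee
Continue $v_1$ for $\tau\ge\tau_1$ as the solution of
\[
\partial_\tau v_1=-6\ep^{-2}\nabla_\ep G(v_1)+\Psi_0(x)F .
\]
Set $v_2=v-v_1$ and $z=e^{ax}v_2$. For fixed $\ep$, the function $z$ stays in $\ell^2$. Finally let
\[
\|v_1\|_\flat^2=\int e^{-|x|}v_1^2,\qquad\mathsf n=\|z\|+\|v_1\|_\flat,\qquad\Gamma=\int_{x\le-1}\chi\phi'v^2\ge0 .
\]
Let $\tau_2\le\infty$ be the largest time so that on $[\tau_1,\tau_2)$
\be\label{boot}
|s-s_0|\le\theta^{1/2},\qquad\|z\|^2+\int_{\tau_1}^\tau\|z\|^2d\tau'\le\theta^{1/2},\qquad\int\se(v_1)\le4\theta .
\ee

\begin{proposition}\label{local}
Let $\theta$ be small and $k$ large. On $[\tau_1,\tau_2)$ the point $(y+CD,\tau)$ is a front point of level $64\theta$, and $\int\se(v_1)\le m_\infty+\delta+Ck^{-1/2}$. Moreover one of the following holds:

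{\rm(i)} $\tau_2<\infty$ and $s(\tau_2)=s_0+\theta^{1/2}$;

{\rm(ii)} $\tau_2=\infty$, and $\Gamma$, $\mathsf n^2$, $|\dot s|$, $\gamma^2$ are integrable in time and tend to zero.
\end{proposition}

\proof We work on $[\tau_1,\tau_2)$, where $\kappa(s)$ is within one percent of $\sqrt{s_0}$.

{\em Step 1: modulation equations.} By \eqref{boot}, the energy ahead of $x=CD$ is at most $16\theta$. Together with Proposition \ref{emerge}(a), this gives the claim on front points as long as $\dot y>0$. The estimate for $\dot y$ proved below shows that this condition persists. By Lemma \ref{cone},
\be\label{behind}
\int_{x\ge-\ell}(v^2+v_2^2)\le C(D+\ell)^A\qquad\forall\,\ell\ge0 .
\ee
Define $L$ by $e^{2aL}=\theta^{-1/4}$. Then $L\ge D/C$ and $\int_{x\ge-L}v_2^2\le\theta^{1/4}$. Hence $\mathsf n$ and $\Gamma$ are $o(1)$.

Differentiating the second condition in \eqref{orth}, and computing as in \eqref{id1}, we get
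\be\label{gamma}
|\gamma|\le C\big(\mathsf n+|\dot s|+\|F\|\big).
\ee
To differentiate the first one, we use the profile equation $6\ep^{-2}\nabla_\ep G(\phi)=(6\ep^{-2}+s)\phi'$. We also use $\int G(\phi)\phi'=0$, which expresses the conservation of energy along the solitary wave. The large terms linear in $v$ cancel, and there remains
\begin{multline*}
\dot s\int\big(G(\phi)-G'(\phi)v\big)\partial_s\phi\\
=(6+\ep^2s)\int\chi\phi'Q-\gamma\int G'(\phi)\phi'v+\int G(\phi)F .
\end{multline*}
Here $Q=\nu(\phi+v)-\nu(\phi)-\nu'(\phi)v$ lies between $\frac12v^2$ and $2v^2$, however large $v$ is in scaled units. The coefficient of $\dot s$ equals $\frac12\partial_s\int\Phi_s^2dx+o(1)$, which is positive. With
\[
\mathsf h=\|F\|^2+\int|F|\,(|U|+\phi),
\]
we conclude that
\be\label{sdot}
C^{-1}\Gamma-C(\mathsf n^2+\mathsf h)\le\dot s\le C(\Gamma+\mathsf n^2+\mathsf h).
\ee
In particular $\dot s$, $\gamma$ and $\dot y-s_0$ are $o(1)$.

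{\em Step 2: the forcing.} We claim that $\int_{\tau_1}^{\tau_2}\mathsf h\,d\tau\le C/k$ if $T_k$ is large enough. Only the term $\int|F|\phi$ requires an argument. We fix $k$, return to unscaled variables, and let constants depend on $w^k$. Let $x(t)$ be the center of $\phi$, and let $\Theta_j$ be one of the terms of $\Theta$. Since $2|f|\phi\le\hat f^2+\Theta\phi^2$, it suffices to show that
\be\label{cross}
\int\sum_m\Theta_j\phi^2\,dt\to0\qquad\text{as }T_k\to\infty ,
\ee
uniformly over the paths under consideration.

Near $x(t)$ the solution carries an energy which is bounded from below. Hence the value of $\Theta_j$ at $x(t)$ is at most $C\|\Theta^{1/2}w\|^2_{\ell^2}$, which is integrable and tends to zero. If $\kappa_j\le\frac32\ep\sqrt{s_0}$, then $\phi^2$ decays faster than $\Theta_j$ varies. So $\sum_m\Theta_j\phi^2\le C\Theta_j(x(t))$, and \eqref{cross} follows. Otherwise $\dot x_j-\dot x\ge\ep^2s_0/6$ at late times. Moreover $|x_j-x|$ is as large as we wish throughout, and $\sum_m\Theta_j\phi^2\le Ce^{-|x_j-x|/C}$. Again \eqref{cross} follows. In both cases $\sum_m\Theta_j\phi^2\to0$ if $\tau_2=\infty$.

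{\em Step 3: estimate of $v_1$.} On the support of $\Psi_0$ we have $|v_1|\le|U|+\phi+C|z|$. By Step 2 and \eqref{boot}, the time integral of $\int\Psi_0|Fv_1|$ is $O(k^{-1/2})$. So \eqref{id2} with $\Psi=1$ gives the stated bound on the energy of $v_1$.

Next apply \eqref{id2} to $v_1$ with $\Psi=1+\tanh(x/2)$. Then $|T_\ep\Psi|\le(1+o(1))\Psi_x$, while $\dot y\ge3$. By \eqref{GN}, the cubic term is at most $C\theta^{1/2}\int\Psi_x\big(G(v_1)^2+(\partial G(v_1))^2\big)$, and it is absorbed. Hence
\be\label{v1}
\int_{\tau_1}^{\tau_2}\|v_1\|_\flat^2\,d\tau\le C\theta .
\ee

{\em Step 4: estimate of $v_2$.} The function $v_2$ solves \eqref{lineq} with
\begin{align*}
h_1&=-6\chi\big(\nu(\phi+v)-\nu(\phi)-\nu(v_1)-2\Phi v_2\big),\\
h_2&=\gamma(\phi'-\Phi')-\dot s\,\partial_s\phi+(1-\Psi_0)F .
\end{align*}
We have $|h_1|\le o(1)|v_2|+C\chi(\phi|v_1|+|v_1v_2|+v_2^2)$. Here $\|e^{ax}\phi v_1\|\le C\|v_1\|_\flat$, and $\|\chi v_1z\|\le C\theta^{1/2}\|z\|_{H^1}$ by \eqref{GN}.

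The essential term is $\int\chi v_2^2z^2$. The region $x\ge-L$ contributes at most $C\theta^{1/4}\|z\|_{H^1}^2$. On an interval $I=[-\ell-1,-\ell]$ with $\ell\ge L$, \eqref{GN} and \eqref{behind} give
\[
\int_I\chi v_2^2z^2\le\frac1L\int_I(\partial z)^2+CL(D+\ell)^{2A}\int_I\chi z^2 .
\]
Now $2a-\kappa\ge0.09\sqrt{s_0}\ge0.18$. By Lemma \ref{waves}(ii), we have on $I$
\[
\chi z^2\le2\chi e^{2ax}(v^2+v_1^2)\le Ce^{-0.18\ell}\big(\chi\phi'v^2+e^{-|x|}v_1^2\big).
\]
Since $L\ge D/C$, the factor $L(D+\ell)^{2A}e^{-0.18\ell}$ is $o(1)$. Summing over $I$ yields
\[
\int\chi v_2^2z^2\le o(1)\big(\|z\|_{H^1}^2+\Gamma+\|v_1\|_\flat^2\big).
\]

By \eqref{orth}, $|\int\Phi v_2|+|\int\zeta_1v_2|\le C\|v_1\|_\flat+o(1)\|z\|$. By \eqref{sdot}, $\dot s^2\le o(1)(\Gamma+\mathsf n^2+\mathsf h)$. In view of \eqref{gamma}, Lemma \ref{linear} applies with
\[
\mathsf b^2\le o(1)\big(\|z\|_{H^1}^2+\Gamma\big)+C\|v_1\|_\flat^2+C\mathsf h .
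\]
Together with \eqref{v1} it gives, for $\tau_1\le\tau<\tau_2$,
\be\label{zest}
\|z(\tau)\|^2+\int_{\tau_1}^\tau\|z\|_{H^1}^2d\tau'\le C\theta+o(1)\int_{\tau_1}^\tau\Gamma\,d\tau' .
\ee

{\em Step 5: conclusion.} Integrate \eqref{sdot} and insert \eqref{v1} and \eqref{zest}. The term $o(1)\int\Gamma$ is absorbed, and we obtain
\[
s(\tau)-s_0\ge C^{-1}\int_{\tau_1}^\tau\Gamma\,d\tau'-C\theta .
\]
Hence $s\ge s_0-C\theta$ and $\int\Gamma\le C\theta^{1/2}$. The right hand side of \eqref{zest} is then $o(1)\theta^{1/2}$. So the only inequality in \eqref{boot} which can become an equality is $s\le s_0+\theta^{1/2}$. This gives (i) if $\tau_2<\infty$.

If $\tau_2=\infty$, the integrability statements follow from \eqref{gamma}, \eqref{sdot}, \eqref{v1} and \eqref{zest}. For fixed $\ep$, both $\|z\|^2$ and $\|v_1\|_\flat^2$ have bounded time derivatives, so $\mathsf n\to0$. By \eqref{behind} also $\Gamma\to0$, and then $\dot s\to0$ and $\gamma\to0$. \qed

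\section{End of proof of Theorem \ref{main}}\label{sec:end}

\noindent{\it Proof of Theorem \ref{extract}.} Let $S^*$ be the supremum of $S(U(0))$ over all admissible limits of the sequence of counterexamples. By Lemma \ref{nonempty} and Proposition \ref{emerge}, $4<S^*\le4K$. Choose an admissible limit with $S(U(0))>\max(4,S^*-\theta)$, and apply Propositions \ref{emerge} and \ref{local}. Note that $s_0>S^*-\theta$.

Suppose that alternative (i) occurs for infinitely many $k$. Ahead of the solitary wave, $\phi$ and $v_2$ decay exponentially. So the front points at the times $\tau_2$ satisfy \eqref{escaping}, with escaping energy at most $m_\infty+\delta<3\theta$. They define a new admissible limit $U'$. Put $s'=s_0+\theta^{1/2}$, and center $x$ at the solitary wave. By \eqref{orth} and \eqref{behind},
\[
\int\big(U'(0)-\Phi_{s'}\big)\Phi_{s'}\,dx=0 .
\]
The test function $\Phi_{s'}^{1/2}$, suitably truncated, then shows that $S(U'(0))\ge s'>S^*$. This is absurd.

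Thus alternative (ii) holds for some $k$. Then $s(\tau)$ converges to a limit larger than $3$, and $\dot y$ has the same limit. It remains to check that $v$ is an asymptotic solution, for this contradicts the choice of $w^k$. We use unscaled variables, and constants may depend on $w^k$. Let $\Theta'=e^{-\kappa_*|m-x(t)|}$ with $\kappa_*=\ep\kappa(s)$. Then $\dot v=-\nabla g(v)+f+f'$, where
\[
f'=-\nabla\big(\chi[\mathcal N(\phi+v)-\mathcal N(\phi)-\mathcal N(v)]\big)+(\dot x-c)\phi'-\dot c\,\partial_c\phi .
\]
By Lemma \ref{waves},
\[
\sum_m\chi\Theta'v^2\le C(\Gamma+\mathsf n^2),\qquad\sum_m\frac{f'^2}{\Theta'}\le C\big(\Gamma+\mathsf n^2+\gamma^2+\dot s^2\big).
\]
Both quantities are integrable and tend to zero. The same is true of $\sum_m\Theta v^2$, by Step 2 of the proof of Proposition \ref{local}.

We still have to bound $\sum_m\Theta'v^2$ on the even sites. Let $\Psi$ be the primitive of $\Theta'$, as a function of the real variable $m$, which vanishes at $-\infty$. Then
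\begin{multline*}
\frac d{dt}\sum_m\Psi e(v)\le-\dot x\sum_m\Theta'e(v)+C\sum_m\Theta'|v_mv_{m+1}|\\
+C|\dot\kappa_*|+C\sum_m(|f|+|f'|)|v| .
\end{multline*}
In each product $v_mv_{m+1}$ one index is odd. By Young's inequality, the right hand side is at most $-\frac14\sum_m\Theta'v^2$ plus an integrable function. Hence $\sum_m\Theta'v^2$ is integrable. It is Lipschitz in $t$, so it tends to zero. Thus $v$ satisfies Definition \ref{asy} with the weight $\Theta+\Theta'$. \qed

\noindent{\it Proof of Theorem \ref{main}.} By the reflection symmetry it suffices to consider the region $m\ge ct$.

Let $\ep$ be a calm scale for an asymptotic solution. At any given time, every sufficiently large $y$ is a front point of level $\theta$. The definition of calmness therefore gives
\be\label{calmfinal}
\limsup_{t\to\infty}\sum_{m\ge ct}e_m\le\theta\ep^3\qquad\text{whenever }c>1+K\ep^2/6 .
\ee

Set $w^{(0)}=w$. As long as $w^{(j-1)}$ has a critical scale $\ep_j$, let $w^{(j)}$ be the remainder provided by Theorem \ref{extract}. Let $c_j$ be the limiting speed and $x_j(t)$ the center of the extracted wave. Since $w^{(j)}\to0$ locally around $x_j(t)$,
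\[
E(w^{(j)})=E(w^{(j-1)})-H(\phi_{c_j}),\qquad H(\phi_{c_j})\ge\ep_j^3/C .
\]
So the construction can be continued, and $\sum_j\ep_j^3<\infty$. For $i<j$, the remainder $w^{(j-1)}$ tends to zero locally around $x_i(t)$, whereas around $x_j(t)$ it approaches a solitary wave. Hence $|x_i-x_j|\to\infty$. This proves (i).

Fix $c>1$. Only finitely many speeds satisfy $c_j\ge c$, and the other waves leave the region $m\ge ct$. Hence for all large $j$, or for the last $j$ if the construction stops,
\[
\limsup_{t\to\infty}\Big\|w-\sum_{c_i\ge c}\phi_{c_i}(\cdot-x_i)\Big\|_{\ell^2(m\ge ct)}=\limsup_{t\to\infty}\|w^{(j)}\|_{\ell^2(m\ge ct)} .
\]
If the construction stops, all scales are calm for the last remainder, and the right hand side vanishes by \eqref{calmfinal}. Otherwise $2\ep_{j+1}$ is calm for $w^{(j)}$. The right hand side is then $O(\ep_{j+1}^{3/2})$, which tends to zero as $j\to\infty$. This proves (iii). Finally (ii) follows from (i), (iii) and the conservation of energy. \qed

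\noindent{\it Proof of Corollary \ref{rigid}.} By the localization assumption, the convergence in Theorem \ref{main}(iii) holds in $\ell^2(\mathbb Z)$ for some $c>1$. By (i), exactly one wave $u_{c_1}$ occurs. Small solitary waves are orbitally stable in $\ell^2$: a solution which starts sufficiently close to a translate of $u_{c_1}$ stays as close as we wish to the set of its translates \cite{Mi1}. As \eqref{fpu} is reversible, we can apply this backwards from arbitrarily late times. Hence $u(0)$ lies in the closure of the set of translates of $u_{c_1}$, and this set is closed. \qed

\appendix

\section{Estimates of the solitary waves}\label{app:waves}

We prove Lemma \ref{waves}. With $\mathcal A$ as in \eqref{test}, the profile equations are
\[
cP=\mathcal A\big(R+\ep^2\nu(R)\big),\qquad c^2R=\mathcal A^2\big(R+\ep^2\nu(R)\big).
\]
The second one reads $R=\mathcal K\nu(R)$, where $\mathcal K$ is the Fourier multiplier
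\[
\frac{\ep^2\,\mathrm{sinc}^2(\ep\eta)}{c^2-\mathrm{sinc}^2(\ep\eta)} .
\]
On the strip $|\operatorname{Im}\eta|\le0.95\sqrt s$, this symbol and its $s$-derivative converge uniformly to $3/(s+\eta^2)$ and its $s$-derivative. This follows from Taylor's formula where $|\ep\eta|$ is small. Elsewhere, all these functions are $O(\ep^2)$.

We work in the algebra of even functions in $H^3$ with weight $\cosh(0.92\sqrt s\,x)$, freezing the weight locally in $s$. There $\Phi_s$ solves $R=3(s-\partial_x^2)^{-1}R^2$. It is a nondegenerate solution, since the kernel of $s-\partial_x^2-6\Phi_s$ is spanned by the odd function $\Phi_s'$. The implicit function theorem now gives (i). By local uniqueness, $R$ is the wave of \cite{FP1}.

For (ii) we use a maximum principle. Let $h$ be continuous, with $h\to0$ at $+\infty$ and $h\ge0$ on $[x_0-2\ep,x_0]$. Assume that $c^2h\ge\mathcal A^2(bh)$ for $x\ge x_0$, where $b\ge0$ and $\sup b<c^2$. Then $h\ge0$ on $[x_0,\infty)$, as one sees by evaluating at a negative minimum.

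By (i), we can fix $x_0\ge2$, independent of $\ep$, so that this principle applies to $h=R$ with $b=1+\ep^2\nu(R)/R$, and to $h=-R'$ with $b=1+\ep^2\nu'(R)$. Using (i) on bounded sets, we get $R\ge0$ everywhere and $-R'\ge0$ for $x\ge1$.

Consequently $c^2(-R')\ge\mathcal A^2(-R')$ for $x\ge x_0$, whereas $\mathcal A^2e^{-\kappa x}=c^2e^{-\kappa x}$. The principle with $b=1$ and $h=-R'-C^{-1}e^{-\kappa x}$ gives the lower bound. For the upper bound take $b=1$ and $h=C(e^{-\kappa x}-e^{-3\kappa x/2})-R$, with $C$ large. This is allowed because
\[
(\mathcal A^2-c^2)e^{-3\kappa x/2}\ge\tfrac14\ep^2\kappa^2e^{-3\kappa x/2},\qquad\nu(R)=O(e^{-1.8\sqrt s\,x}).
\]
The bounds on $P$ follow from the first profile equation. \qed

\section{Auxiliary lemmas}

The first lemma uses the description of semibounded Schr\"odinger operators by the Miura map; compare \cite{KPST}.

\begin{lemma}\label{miura}
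There is an absolute constant $\Lambda$ with the following property. If $U\in L^2_{loc}(\mathbb R)$, $\int\rho U_x^2dx<\infty$ and $S(U)\le4$, then
\[
\int\rho\,(4U^3-3U_x^2)+\rho''U^2\;dx<\Lambda .
\]
\end{lemma}

\proof As $S(U)\le4$, the equation $\psi''=(1-U)\psi$ has a solution which is positive on $[-1,1]$. With $\omega=-\psi'/\psi$ we have $U=1+d$, where $d=\omega'-\omega^2$. The integral to be estimated is at most
\[
-2\int\rho\,(d'^2-2d^3)+C\int\zeta_0^4(1+d^2).
\]
Now
\[
d'^2-2d^3=\omega''^2+10\omega^2\omega'^2+2\omega^6-\big(2\omega\omega'^2+\tfrac65\omega^5\big)' .
\]
Integrate the last term by parts. There are no boundary terms, since $\omega\in H^1(-1,1)$ and $\rho$ vanishes to high order at $\pm1$. It remains to bound
\[
\int\zeta_0^5\big(|\omega|\omega'^2+|\omega|^5\big)+\zeta_0^4\big(\omega'^2+\omega^4\big)
\]
by $\delta\int\zeta_0^6(\omega''^2+\omega^2\omega'^2+\omega^6)+C_\delta$, for any $\delta>0$. This follows from Young's inequality and from
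\[
\int\zeta_0^4\omega'^2=-\int\zeta_0^4\omega\omega''+\frac12\int(\zeta_0^4)''\omega^2\le\delta\int\zeta_0^6\omega''^2+C_\delta\int\zeta_0^2\omega^2 .
\]
\qed

\begin{lemma}\label{lax}
Let $U$ solve \eqref{kdv}. Assume that $U$ is continuous in $\tau$ with values in $L^2_{loc}$, and that $U_x\in L^2_{loc}(dx\,d\tau)$. Then every solution of the first equation in \eqref{laxsys} at one time extends uniquely to a solution of \eqref{laxsys}, with $\psi$, $\psi_x$ continuous and $\psi_\tau\in L^2_{loc}$.
\end{lemma}

\proof Let $q$ be a continuous potential with $q_x=U$ and $q_\tau=-U_{xx}-3U^2$. In the unknowns $Y=(\psi,\psi_x+q\psi)$, the system \eqref{laxsys} takes the form $Y_x=\mathsf AY$, $Y_\tau=\mathsf BY$. The matrix $\mathsf A$ is polynomial in $q$, hence continuous. The terms $U_{xx}$ cancel in $\mathsf B$, whose entries are linear in $U_x$, $U$, $U^2$ with continuous coefficients. So $\mathsf B\in L^2_{loc}$. Equation \eqref{kdv} gives $\mathsf A_\tau-\mathsf B_x+[\mathsf A,\mathsf B]=0$ in the sense of distributions.

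Denote mollification in $x$ by an index $\delta$. Let $\mathsf Y^\delta$ solve $\mathsf Y^\delta_x=\mathsf A_\delta\mathsf Y^\delta$ with $\mathsf Y^\delta(x_0,\tau)=\mathrm{Id}$. By variation of constants,
\begin{multline*}
(\mathsf Y^\delta)^{-1}\mathsf Y^\delta_\tau=(\mathsf Y^\delta)^{-1}\mathsf B_\delta\mathsf Y^\delta-\mathsf B_\delta(x_0,\tau)\\
+\int_{x_0}^x(\mathsf Y^\delta)^{-1}\big([\mathsf A_\delta,\mathsf B_\delta]-[\mathsf A,\mathsf B]_\delta\big)\mathsf Y^\delta dx' .
\end{multline*}
The last term tends to zero in $L^2_{loc}$. For almost every $x_0$ we can pass to the limit along a subsequence, and we obtain $\mathsf Y_\tau=\mathsf B\mathsf Y-\mathsf Y\mathsf B(x_0,\tau)$. The solutions of \eqref{laxsys} are therefore $Y=\mathsf Y\,Y_0(\tau)$, where $\dot Y_0=\mathsf B(x_0,\tau)Y_0$. \qed

\end{document}
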